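# Continuous sections of families of curves and Farb's point-choosing problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if a family of curves of genus at least two over a smooth quasi-projective base has at least two moduli, then every continuous section is homotopic to a unique algebraic section. This is the topological analogue of Grothendieck's section conjecture, which is known to fail for families with one modulus. We use it to settle Farb's continuous point-choosing problem for plane curves: one can continuously choose $n$ distinct points on every smooth plane curve of degree $d$ if and only if $d=3$ and $n\equiv 0,9,27,36,72,81,99\pmod{108}$. We also prove Farb's conjecture that the universal smooth hypersurface has no continuous section.

## 1. Introduction

All varieties are complex. A *family of curves* is a smooth projective morphism $\pi\colon X\to B$ with connected fibres of genus $g\ge2$, where $B$ is smooth, connected and quasi-projective. Its *variation* is the dimension of the image of $B$ in $\mathcal M_g$. Homotopies of sections are always through sections.

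**Theorem A.** *Let $X\to B$ be a family of curves of variation at least $2$. Then every continuous section is homotopic to a unique algebraic section.*

The fibres are aspherical with centreless fundamental group. So, equivalently, algebraic sections correspond bijectively to $\pi_1(X_b)$-conjugacy classes of splittings of the sequence of topological fundamental groups
$$1\to\pi_1(X_b)\to\pi_1(X)\to\pi_1(B)\to1 .$$
Nothing is assumed about the monodromy, or about the behaviour of the section at infinity.

Let $U_{d,N}$ be the space of smooth hypersurfaces of degree $d$ in $\mathbb P^N$. An *$n$-multisection* over $U_{d,N}$ is a continuous choice of $n\geq 1$ distinct unordered points on each of them. Farb [F, Question 3.1] asked when one exists.

**Theorem B.** *There is an $n$-multisection over $U_{d,2}$ if and only if*
$$d=3\quad\text{and}\quad n\equiv 0,\,9,\,27,\,36,\,72,\,81\ \text{or}\ 99\pmod{108}.$$
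*For $d\neq3$, the universal plane curve has no continuous section over any finite covering space of $U_{d,2}$.*

**Theorem C.** *For $d\ge2$ and $N\ge2$, the universal hypersurface over $U_{d,N}$ has no continuous section.*

Theorem C proves [F, Conjecture 3.2]. Its proof is short and independent of Theorem A. Theorem A also has the following consequence.

**Corollary D.** *For $g\ge3$, the Birman sequence $1\to\pi_1(S_g)\to\mathrm{Mod}_{g,1}\to\mathrm{Mod}_g\to1$ does not split over any finite-index subgroup. For $g=2$, every such splitting is given, on a smaller finite-index subgroup, by a Weierstrass point.*

### Previous results

*Choosing points.* For cubics, W. Chen [ChW] proved that $9\mid n$. Banerjee and Chen [BC] excluded $n=18$ and constructed multisections of all the degrees listed in Theorem B, so the existence part of that theorem is theirs. Yao [Y] excluded $n\equiv18\pmod{36}$, leaving $n\equiv45,63\pmod{108}$ open. I know of no earlier result excluding all multisections for any $d\ge4$.

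*Sections of families.* Xu [X] formulated the topological section conjecture for Kodaira fibrations, and proved injectivity under a monodromy hypothesis. In an appendix to [X], Lee and Serván showed that surjectivity can fail. Hence the bound $2$ in Theorem A is sharp.

The earlier positive results known to me concern universal families and their close relatives. L. Chen [ChL] classified the sections of the universal pointed surface bundle. Chen and Salter [CS] proved Corollary D for $g\ge4$. Luo and Watanabe [LW1] proved it in genus $3$ for subgroups containing the Johnson kernel. For arithmetic analogues see [Ha, LW2]. We make no claim about profinite fundamental groups.

### Method

We find a critical point of $\int_B|\bar\partial s|^2$ in the given homotopy class. We then show that it is holomorphic by a version of Siu's Bochner argument [Si]; see [LS] for related identities for fibre bundles.

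The main difficulty is that $B$ is not compact. For the hyperbolic metrics on the fibres, a section that winds around the boundary can have infinite energy. Daskalopoulos and Mese [DM] developed a theory of infinite-energy pluriharmonic maps to the Weil–Petersson completion of Teichmüller space. We avoid infinite energy altogether. Positivity of the relative canonical bundle gives a metric on the vertical tangent bundle which has the required curvature and *decays like a power of the distance to the boundary*. On the other hand, every homotopy class contains a section whose logarithmic derivative grows only like a power of the logarithm of that distance.

### The fibrewise universal cover

Given a continuous section $s_0$, let $\hat X\to X$ be the covering space whose fibre over $b\in B$ is the universal cover of $X_b$ based at $s_0(b)$. Its formation commutes with base change, and up to isomorphism it depends only on the homotopy class of $s_0$. The section $s_0$ lifts canonically, and the fibres of $\hat X\to B$ are discs. Thus a section of $X$ is homotopic to $s_0$ if and only if it lifts to $\hat X$.

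## 2. A nonlinear vanishing theorem

In this section $(B,\omega)$ is a connected complete Kähler surface, and $\pi\colon X\to B$ is a proper holomorphic submersion with connected one-dimensional fibres. Let $V=\ker d\pi$, and use local holomorphic coordinates $(t^1,t^2,z)$ with $\pi=(t^1,t^2)$. A Hermitian metric $h$ on $V$ is *negative* if $\varphi=\log|\partial_z|_h^2$ is strictly plurisubharmonic in all three variables.

For a smooth section $s$, the antilinear part $\bar\partial s$ of $ds$ is a $(0,1)$-form with values in $s^*V$.

**Theorem 2.1.** *Suppose that $h$ is negative and that $s_0$ is a smooth section with $\int_B|\bar\partial s_0|^2<\infty$. Then $\hat X\to B$ has a holomorphic section.*

The metric $e^\varphi|dz|^2$ makes each fibre $\hat X_b$ a complete simply connected surface of negative curvature. Its Levi-Civita connection is the restriction of the Chern connection $\nabla=d+\partial\varphi$ of $V$. Geodesics, distances and exponential maps in $\hat X$ are always taken fibrewise.

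### 2.1. The equation and its linearization

Completing the square gives
$$\partial\bar\partial\varphi=\varphi_{z\bar z}\,\theta\wedge\bar\theta+\sum c_{j\bar k}\,dt^j\wedge d\bar t^k,\qquad \theta=dz+\sum_j\frac{\varphi_{j\bar z}}{\varphi_{z\bar z}}\,dt^j,$$
where $(c_{j\bar k})$ is positive definite. Both $\theta\otimes\partial_z$ and $c=i\sum c_{j\bar k}dt^j\wedge d\bar t^k$ are independent of the coordinates. Write $\omega=i\sum\omega_{j\bar k}dt^j\wedge d\bar t^k$ and set
$$\kappa=e^{-\varphi}\varphi_{z\bar z},\qquad \Delta=\sum\omega^{j\bar k}\partial_j\partial_{\bar k},\qquad \mu(b)=\tfrac12\min_{X_b}\sum\omega^{j\bar k}c_{j\bar k}.$$
The functions $\kappa$ and $\mu$ are positive and continuous.

For a smooth section $s$, decompose $s^*(\theta\otimes\partial_z)=\beta+\alpha$ into types $(1,0)$ and $(0,1)$. Then $\alpha=\bar\partial s$. The pulled-back connection on $s^*V$ has connection form $\sum\varphi_jdt^j+\varphi_z\,ds$. Therefore
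$$(\nabla\alpha)^{0,2}=\bar\partial\bar\partial s+\varphi_z\,\bar\partial s\wedge\bar\partial s=0. \tag{1}$$
Define a section of $s^*V$ by
$$\tau(s)=\sum\omega^{j\bar k}\nabla_j\alpha_{\bar k}=\sum\omega^{j\bar k}\big(s_{j\bar k}+\varphi_zs_js_{\bar k}+\varphi_js_{\bar k}\big)\partial_z .$$

Let $s_u$ be sections depending on a real parameter $u$, and put $v=\partial_us_u$. Then
$$\nabla_u\alpha_{\bar k}=v_{\bar k}+\varphi_z\,v\,s_{\bar k}=\nabla_{\bar k}v. \tag{2}$$
The curvature of $V$ is $-\partial\bar\partial\varphi$. Expressing $V$-valued forms in a local unit frame, its pullback under $(b,u)\mapsto s_u(b)$ is
$$R=-\kappa\,\Xi\wedge\bar\Xi-\sum c_{j\bar k}\,dt^j\wedge d\bar t^k,\qquad \Xi=\beta+\alpha+v\,du. \tag{3}$$

**Lemma 2.2.** *Let $\square=\frac12\sum\omega^{j\bar k}(\nabla_j\nabla_{\bar k}+\nabla_{\bar k}\nabla_j)$. Then $\nabla_u\tau(s_u)=\square v-Qv$, where $Q$ is a real-linear bundle endomorphism with $\operatorname{Re}\langle Qv,v\rangle\ge\mu|v|^2$.*

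*Proof.* Work at a point where $\omega_{j\bar k}=\delta_{jk}$. By (3),
$$R(\partial_u,\partial_j)=-\kappa\,(v\,\overline{\alpha_{\bar j}}-\beta_j\bar v),\qquad R(\partial_j,\partial_{\bar j})=-\kappa\,(|\beta_j|^2-|\alpha_{\bar j}|^2)-c_{j\bar j}.$$
By (2),
$$\nabla_u\tau=\square v+\sum_j\Big(\tfrac12R(\partial_j,\partial_{\bar j})v+R(\partial_u,\partial_j)\alpha_{\bar j}\Big).$$
Hence
$$Qv=\sum_j\Big(\tfrac12c_{j\bar j}\,v+\tfrac\kappa2\big(|\alpha_{\bar j}|^2+|\beta_j|^2\big)v-\kappa\,\alpha_{\bar j}\beta_j\,\bar v\Big).$$
The inequality follows from $2|\alpha_{\bar j}\beta_j|\le|\alpha_{\bar j}|^2+|\beta_j|^2$. ∎

Now let $s$ be a smooth section of $\hat X$. Let $s_u$, $0\le u\le1$, be the geodesic homotopy from $s_0$ to $s_1=s$. Then $\nabla_uv=0$, and $r=|v|$ is the distance from $s_0$ to $s$. Since $\Delta|v|^2\ge2\operatorname{Re}\langle\square v,v\rangle$, Lemma 2.2 gives
$$\frac{\partial}{\partial u}\,2\operatorname{Re}\langle\tau(s_u),v\rangle\le\Delta(r^2)-2\mu r^2. \tag{4}$$

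### 2.2. The Dirichlet problem

Put $\tau_0=\tau(s_0)$ and $s_*=\exp_{s_0}(-\tau_0)$. Let $G$ be the fibrewise gradient on $\hat X$ of the function $\frac12\operatorname{dist}(\cdot,s_*)^2$. This function is smooth and fibrewise convex, and $G(s_0)=\tau_0$. On a smoothly bounded domain $\Omega\Subset B$, consider the equations
$$\tau(s)=\lambda G(s),\qquad 0\le\lambda\le1. \tag{5}$$

**Lemma 2.3.** *Smooth solutions of (5) on $\bar\Omega$ with values in a fixed compact subset of $\hat X$ are bounded in every $C^k$ norm on compact subsets of $\Omega$. Those equal to $s_0$ on $\partial\Omega$ are bounded in every $C^k(\bar\Omega)$ norm.*

*Proof.* Write $s=\exp_{s_0}w$ and trivialize $s_0^*V$ locally. Then (5) has the form
$$\Delta w+\Gamma(t,w)(dw,dw)=A(t,w)\,dw+A'(t,w,\lambda)$$
with smooth coefficients. With $t$ frozen in the coefficients, the left side is the harmonic map operator from flat $\mathbb R^4$ to $\hat X_t$. By linear elliptic estimates it suffices to bound $dw$.

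Let $\delta=\operatorname{dist}(\cdot,\partial\Omega)$ for the first assertion, and $\delta=1$ for the second. Suppose that $\max\delta|dw_i|\to\infty$ for a sequence of solutions. Take maximum points $b_i$, which we may assume converge to a point $b$. Dilate coordinates about $b_i$ by the factor $|dw_i(b_i)|$.

The rescaled maps have locally uniformly bounded gradients. By the $W^{2,p}$ estimates, a subsequence converges in $C^1_{\rm loc}$, up to the boundary if there is one. The limit $w_\infty$ is a nonconstant harmonic map to $\hat X_b$ with bounded image. It is defined either on $\mathbb R^4$, or on a half-space with $w_\infty=0$ on the boundary.

The first case contradicts Cheng's Liouville theorem [Che]: a bounded harmonic map from Euclidean space to a complete simply connected manifold of nonpositive curvature is constant. In the second case $|w_\infty|^2$ is subharmonic, because squared distance is convex. It is bounded and vanishes on the boundary of the half-space, so it vanishes identically. This is again a contradiction. ∎

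**Lemma 2.4.** *There is a smooth section $s$ of $\hat X$ over $\bar\Omega$ with $\tau(s)=0$ and $s=s_0$ on $\partial\Omega$. Its distance $r$ from $s_0$ satisfies*
$$\Delta(r^2)\ge2\mu r^2-2|\tau_0|\,r, \tag{6}$$
$$\int_\Omega|\bar\partial s|^2+\int_\Omega\mu r^2\le\int_\Omega|\bar\partial s_0|^2. \tag{7}$$

*Proof.* Let $I$ be the set of $\lambda\in[0,1]$ for which (5) has a solution with boundary values $s_0$. It contains $1$.

At a solution, the linearized operator is $\square-Q-\lambda\nabla G$. Here $\square$ is a nonpositive connection Laplacian, $Q>0$, and the fibrewise Hessian $\nabla G$ is nonnegative. So the linearized Dirichlet problem is invertible on Hölder spaces, and $I$ is open.

For a solution $s$, convexity gives
$$\operatorname{Re}\langle G(s),v|_{u=1}\rangle\ge\operatorname{Re}\langle\tau_0,v|_{u=0}\rangle .$$
Integrating (4) over $u$ therefore yields
$$\Delta(r^2)-2\mu r^2\ge-2(1-\lambda)\operatorname{Re}\langle\tau_0,v|_{u=0}\rangle,$$
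which implies (6) for every $\lambda\in I$. The maximum principle gives $r\le\max_{\bar\Omega}(|\tau_0|/\mu)$. By Lemma 2.3, $I$ is closed. Hence $0\in I$.

Take the solution with $\lambda=0$, and put $e(u)=\int_\Omega|\bar\partial s_u|^2$. Since $\omega$ is Kähler and $v=0$ on $\partial\Omega$, equation (2) and integration by parts give
$$e'(u)=-2\int_\Omega\operatorname{Re}\langle\tau(s_u),v\rangle .$$
In particular $e'(1)=0$. The function $r^2$ vanishes to second order on $\partial\Omega$, so $\int_\Omega\Delta(r^2)=0$. Thus (4) gives $e''\ge2\int_\Omega\mu r^2$, and (7) follows from Taylor's formula at $u=1$. ∎

### 2.3. Proof of Theorem 2.1

Apply Lemma 2.4 to an exhaustion of $B$. By (7), the functions $r^2$ are bounded in $L^1_{\rm loc}$. By (6), they satisfy $\Delta(r^2)\ge-|\tau_0|^2/(2\mu)$. The mean value inequality for subsolutions [GT, Theorem 9.20] shows that they are locally uniformly bounded.

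By Lemma 2.3, a subsequence of the solutions converges smoothly on compact sets to a section $s$ of $\hat X$ with $\tau(s)=0$. By (7), $\alpha=\bar\partial s$ is square integrable.

By (1) and $\tau(s)=0$, the form $\nabla\alpha$ is a primitive $(1,1)$-form, and so is anti-self-dual. Let $\chi$ be a real test function and $\gamma=\chi\alpha$. The self-dual part of $\nabla\gamma$ is then $(d\chi\wedge\alpha)^+$. In local unit frames,
$$d(\nabla\gamma\wedge\bar\gamma)=R\wedge\gamma\wedge\bar\gamma+\nabla\gamma\wedge\overline{\nabla\gamma}.$$
The terms of (3) containing $\alpha$ or $\bar\alpha$ vanish when multiplied by $\gamma\wedge\bar\gamma$. Stokes' theorem therefore gives
$$\int_B(i\kappa\,\beta\wedge\bar\beta+c)\wedge i\bar\gamma\wedge\gamma=\int_B\big(|(\nabla\gamma)^+|^2-|(\nabla\gamma)^-|^2\big).$$
Both $\beta$ and $\bar\gamma$ have type $(1,0)$, so the term containing $\beta$ is nonnegative. Hence
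$$\int_B\chi^2\,c\wedge i\bar\alpha\wedge\alpha\le C\int_B|d\chi|^2|\alpha|^2$$
with an absolute constant $C$.

By completeness, we can choose $\chi$ equal to $1$ on any given compact set, with $\sup|d\chi|$ arbitrarily small. Since $c$ is positive definite and $\alpha\in L^2$, we conclude that $\alpha=0$. ∎

## 3. Sections of finite energy

A *permitted base change* is a finite sequence of replacements of $B$ by a dense Zariski open subset or by a connected finite étale cover.

**Proposition 3.1.** *Let $X\to B$ be a family of curves with $\dim B=2$ and variation $2$. After a permitted base change, there are a complete Kähler metric on $B$ and a negative metric on $V$ such that every continuous section is homotopic to a smooth section $s_0$ with $\int_B|\bar\partial s_0|^2<\infty$.*

### 3.1. A decaying negative metric

By stable reduction, after a permitted base change the family extends to a stable curve $f\colon Y\to\bar B$ over a smooth projective compactification of $B$. Let $K$ be its relative dualizing sheaf.

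We use the following positivity theorem, which goes back to Viehweg and Kollár; see [KP, Theorem 1.3]. *For a stable family of maximal variation over a normal projective base, with smooth general fibre, $f_*K^{\nu}$ is big for all sufficiently divisible $\nu$.* Bigness means that, given an ample line bundle $A$, the bundle $\operatorname{Sym}^a(f_*K^\nu)\otimes A^{-1}$ is generated by global sections over a dense open set for some $a>0$. Fix such $\nu\ge3$, $A$ and $a$.

Shrink $B$ so that it lies in this open set and is the complement of an effective divisor $D'$. The sections of $K^{\nu a}\otimes f^*A^{-1}$ have no common zero on $X$ and embed each fibre of $X$. Choose $k>0$ with $A^k(-D')$ very ample, and put $m=\nu ak$. Then the sections of
$$K^m(-f^*D')=(K^{\nu a}\otimes f^*A^{-1})^k\otimes f^*\big(A^k(-D')\big)$$
define an immersion of $X$ into projective space. Regard a basis $\sigma_i$ of these sections as sections of $K^m$, and define a metric on $V$ by
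$$|v|_h^2=\Big(\sum_i|\sigma_i(v^{\otimes m})|^2\Big)^{1/m}.$$
The form $i\partial\bar\partial\varphi$ is a positive multiple of the pullback of the Fubini–Study form. So $h$ is negative.

Blow up boundary points until $D=\bar B\setminus B$ has simple normal crossings, and pull back $Y$ and the $\sigma_i$. Each $\sigma_i$ is divisible by a local equation of $D$. Put
$$\ell=-\log\|s_D\|,$$
where $s_D$ is the canonical section of $\mathcal O(D)$ and the smooth norm is scaled so that $\ell\ge1$. We also regard $\ell$ as a function on $X$. It is proper on both $B$ and $X$.

Where $D=\{t_1\cdots t_p=0\}$, the space $Y$ has local equation $zw=t_1^{a_1}\cdots t_p^{a_p}$ near a node of a fibre. Thus $Y$ is toroidal. Let $\bar X\to Y$ be a toroidal resolution [N]. It is an isomorphism over $X$, and $E=\bar X\setminus X$ has normal crossings. The map
$$d\pi\colon T_{\bar X}(-\log E)\longrightarrow\pi^*T_{\bar B}(-\log D) \tag{8}$$
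is surjective. Indeed, near a node $t_j\partial_{t_j}$ lifts to the torus vector field $t_j\partial_{t_j}+a_jz\partial_z$, and torus vector fields lift to logarithmic fields on a toroidal resolution. The remaining lifts are given by the local product structure.

Choose smooth Hermitian metrics on the two logarithmic tangent bundles. They induce metrics on $X$ and $B$, which we call *cylindrical*. The local generators $dz$ or $dz/z$ of $K$ pull back to logarithmic forms on $\bar X$. Since the $\sigma_i$ are divisible by an equation of $D$, compactness gives
$$|v|_h\le Ce^{-\ell/m}\,|v|_{\rm cyl}\qquad(v\in V). \tag{9}$$

### 3.2. Sections of slow growth

**Lemma 3.2.** *Every continuous section is homotopic to a smooth section $s_0$ with $|ds_0|\le C\ell^{C}$ in the cylindrical metrics, for some constant $C$.*

*Proof.* We construct compatible flows on $B$ and $X$, and use them to transport the section outward from a compact set.

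*Local models.* Consider a chart $(x_1,\dots,x_n)$ of $\bar B$ or $\bar X$ with boundary $x_1\cdots x_p=0$. Its *logarithmic coordinates* are the real and imaginary parts of $\log x_1,\dots,\log x_p,x_{p+1},\dots,x_n$.

Call a smooth function on the complement of the boundary *controlled* if it and its first derivatives in these coordinates are bounded, locally on the compactification. Controlled functions form a ring containing the smooth functions on the compactification. The notion is independent of the chart. It extends to sections of the logarithmic tangent bundles and their pullbacks.

In each chart define a real vector field $\eta_0$ by
$$\eta_0(x_j)=x_j\log|x_j|\quad(j\le p),\qquad\eta_0(x_j)=0\quad(j>p).$$
It is linear in logarithmic coordinates. Since $x_j\log|x_j|$ is controlled, $\eta_0(\psi)$ is controlled for every function $\psi$ that is smooth across the boundary.

Let $F$ be a holomorphic map between open subsets of two charts which maps non-boundary points to non-boundary points. We claim that $dF(\eta_0)-\eta_0'\circ F$ is controlled, where $\eta_0'$ is the model field of the target. For a non-boundary coordinate $x'$ of the target, we have just seen that $\eta_0(x'\circ F)$ is controlled. For a boundary coordinate, locally $x'\circ F=e^\psi\prod_{j\le p}x_j^{b_j}$ with $\psi$ holomorphic. Then
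$$\eta_0\big(\log(x'\circ F)\big)-\log|x'\circ F|=\eta_0(\psi)-\operatorname{Re}\psi,$$
which is controlled. This proves the claim.

*Global fields.* Patch the model fields using partitions of unity on $\bar B$ and $\bar X$. By the claim for coordinate changes, we obtain fields $\eta$ on $B$ and $\eta'$ on $X$ which differ from each local model by a controlled field. By the claim for $\pi$, the difference $d\pi(\eta')-\eta\circ\pi$ is controlled. Choose a smooth right inverse $H$ of (8) and put
$$\tilde\eta=\eta'-H\big(d\pi(\eta')-\eta\circ\pi\big).$$
This field projects to $\eta$, and it still differs from each local model by a controlled field.

From the local models we get
$$|\eta|,\ |\tilde\eta|\le C\ell,\qquad|d\ell|\le C,\qquad\eta(\ell)=\ell+O(1).$$
Since $\ell$ is proper, the flows $\Phi_T$ of $\eta$ and $\tilde\Phi_T$ of $\tilde\eta$ are complete.

The Lie derivatives of the cylindrical metrics along these fields are bounded. Indeed, in logarithmic coordinates the fields have bounded first derivatives. The metric coefficients are smooth across the boundary, so their derivatives along the fields are bounded as well. Gronwall's inequality gives
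$$|d\Phi_T|,\ |d\tilde\Phi_T|\le e^{C|T|}. \tag{10}$$

*Transporting the section.* Choose $\ell_0\ge 2$ so that $\eta(\ell)\ge\ell/2$ on $\{\ell\ge\ell_0\}$. For $b$ in this set, there is a unique $T(b)\ge0$ with $\ell(\Phi_{-T(b)}b)=\ell_0$. The function $T$ is smooth and satisfies $T\le2\log\ell$. Implicit differentiation and (10) give $|dT|\le C\ell^C$.

Choose a smooth function $\rho\ge0$ on $B$ which equals $T$ outside a compact set. Let $s$ be a smooth section in the given homotopy class, and define
$$s_0(b)=\tilde\Phi_{\rho(b)}\Big(s\big(\Phi_{-\rho(b)}b\big)\Big).$$
This is a section, and scaling $\rho$ to zero gives a homotopy to $s$. The points $\Phi_{-\rho(b)}b$ stay in a compact set, where $ds$ is bounded. The chain rule and the estimates above give $|ds_0|\le C\ell^C$. ∎

*Proof of Proposition 3.1.* Give $B$ a Kähler metric $\omega$ of Poincaré type [CG]. Near $D=\{t_1\cdots t_p=0\}$ it is comparable to
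$$\sum_{j\le p}\frac{|dt_j|^2}{|t_j|^2\log^2|t_j|}+\sum_{j>p}|dt_j|^2 .$$
It is complete and has finite volume, and its unit vectors have cylindrical length at most $C\ell$. By Lemma 3.2 and (9),
$$|\bar\partial s_0|_{\omega,h}\le C\ell^{\,C+1}e^{-\ell/m}.$$
This function is bounded, hence square integrable. ∎

## 4. Proofs of Theorem A and Corollary D

Write $\mathcal T_{g,n}$ for Teichmüller space. We use two classical theorems.

* **Bers [Be].** The fibrewise universal cover of the universal curve over $\mathcal T_g$ is biholomorphic over $\mathcal T_g$ to $\mathcal T_{g,1}$, and also to a domain in $\mathcal T_g\times\mathbb C$.
* **Imayoshi–Shiga [IS].** Two nonconstant holomorphic maps from the universal cover of a smooth quasi-projective curve to $\mathcal T_{g,n}$ coincide if they are equivariant for the same homomorphism to $\mathrm{Mod}_{g,n}$.

**Lemma 4.1.** *Let $X\to B$ be a family of curves of positive variation, with a continuous section $s_0$.*

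1. *$\hat X\to B$ has at most one holomorphic section.*
2. *Every holomorphic section of $X\to B$ is algebraic.*
3. *If $\hat X$ has a holomorphic section after a permitted base change, then it has one over $B$.*

*Proof.* (1) A general point of $B$ lies on a smooth curve over which the variation is positive. So we may assume that $\dim B=1$. Over the universal cover $\tilde B$, the space $\hat X$ is the pullback of $\mathcal T_{g,1}\to\mathcal T_g$. A holomorphic section therefore gives a nonconstant holomorphic map $\tilde B\to\mathcal T_{g,1}$. This map is equivariant for the homomorphism determined by $s_0$, so the theorem of Imayoshi and Shiga applies.

(2) This is well known; we recall a proof using the Kodaira–Parshin construction. Let $X'\to X$ be the finite étale cover whose points over $x\in X_b$ are the triple covers of $X_b$, totally ramified over $x$ and unramified elsewhere, with a level-$3$ structure. Such covers exist because a $3$-cycle is a commutator in $S_3$. Taking Jacobians gives a morphism $j\colon X'\to\mathcal A$ to a Siegel modular variety of level $3$. By the theorems of Torelli and de Franchis, $X'\to B\times\mathcal A$ is quasi-finite.

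A holomorphic section $s$ lifts to $s'\colon B'\to X'$ for a finite étale cover $B'\to B$. By Borel's theorem [Bo], every holomorphic map from a smooth variety to $\mathcal A$ is algebraic; in particular $j\circ s'$ is. The graph of $s'$ lies in the algebraic set $B'\times_{B\times\mathcal A}X'$, which is quasi-finite over $B'$. For dimension reasons the graph is a union of irreducible components. Hence $s'$ and $s$ are algebraic.

(3) For a finite étale cover, pass to a Galois closure. By (1) the section is Galois invariant, so it descends.

Now let $B'\subset B$ be a dense Zariski open subset. By (2), a holomorphic section of $\hat X$ over $B'$ projects to a rational section of $X\to B$. This extends to a morphism $s$, because $B$ is smooth and the fibres of the projective morphism $\pi$ contain no rational curves. Since $\pi_1(B')\to\pi_1(B)$ is surjective, the lift of $s$ to the covering space $\hat X$ extends over $B$. ∎

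*Proof of Theorem A.* By parts (1) and (2) of Lemma 4.1, it suffices to find a holomorphic section of $\hat X$. If $\dim B=2$, one exists by Proposition 3.1, Theorem 2.1 and Lemma 4.1(3).

Let $n=\dim B>2$. The Kodaira–Spencer map has rank at least $2$ at a general point. Choose general algebraic local coordinates $t_1,\dots,t_n$ there. After shrinking $B$, they are étale coordinates everywhere, and the Kodaira–Spencer map is everywhere injective on each coordinate $2$-plane.

For $b\in B$, let $L_i(b)$ be the connected component through $b$ of the locus where all coordinates except $t_i$ are constant. Define $S_{ij}(b)$ similarly, letting $t_i$ and $t_j$ vary. By the surface case, $\hat X$ has a holomorphic section over each $S_{ij}(b)$. By Lemma 4.1(1), its restriction to $L_i(b)$ is the unique holomorphic section over that curve.

Consequently all these sections have the same value $s(b)$ at $b$. The resulting section $s$ of $\hat X$ is holomorphic along every coordinate curve. Locally over $B$, Bers' theorem embeds $\hat X$ in $B\times\mathbb C$. Hartogs' theorem on separate holomorphy now shows that $s$ is holomorphic. Finally, apply Lemma 4.1(3). ∎

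*Proof of Corollary D.* Suppose that the sequence splits over a finite-index subgroup $\Gamma$. We may assume that $\Gamma$ lies in the level-$3$ subgroup. Then $\mathcal T_g/\Gamma$ is smooth and quasi-projective, and its universal curve has variation $3g-3\geq 3$. By Theorem A, the splitting comes from a holomorphic section. Hubbard [Hu] proved that the universal curve over $\mathcal T_g$ has no holomorphic section for $g\ge3$, and only the six Weierstrass sections for $g=2$. ∎

## 5. Plane curves of degree at least four

We first locate the holomorphic sections of certain families of covers of $\mathbb P^1$. Results of this kind, and the use of norm-one projections to prove them, are due to Hubbard [Hu] and Earle–Kra [EK]. We include a short proof of the case we need.

**Lemma 5.1.** *Let $k\ge5$. Let $C_t\to\mathbb P^1$, for $t\in\mathcal T_{0,k}$, be a holomorphic family of covers of degree $m\geq 2$ and genus $g\ge2$, totally ramified over the $k$ marked points and unramified elsewhere. Then every holomorphic section takes its values in the ramification points.*

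*Proof.* Suppose that a section has an unramified value $x$ on a fibre $p\colon C\to\mathbb P^1$ with branch set $A$. Write $Q(\cdot)$ for the space of integrable holomorphic quadratic differentials with its $L^1$ norm.

The section defines a holomorphic map $\mathcal T_{0,k}\to\mathcal T_{g,1}$. By Royden's theorem, the Teichmüller and Kobayashi metrics agree [Ga, Chapter 7]. Hence the coderivative
$$P\colon Q(C\setminus\{x\})\to Q(\mathbb P^1\setminus A)$$
has norm at most $1$. On $Q(C)$ it is dual to pullback of Beltrami differentials, so it equals the trace $p_*$ there. For $q\in Q(\mathbb P^1\setminus A)$ we have
$$p^*q\in Q(C),\qquad P(p^*q)=mq,\qquad\|p^*q\|=m\|q\|.$$

Choose $\psi\in Q(C\setminus\{x\})$ with a pole at $x$, and put $\phi=\psi-\frac1mp^*P\psi$. Then $P\phi=0$, so $\|p^*q+\varepsilon\phi\|\ge\|p^*q\|$ for all $\varepsilon\in\mathbb C$. Differentiating at $\varepsilon=0$ gives
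$$\int_{\mathbb P^1}(p_*\phi)\,\frac{\bar q}{|q|}=0\qquad\text{for all nonzero }q\in Q(\mathbb P^1\setminus A). \tag{11}$$
Since $x$ is unramified, $p_*\phi$ has a pole at $p(x)$. In particular it is nonzero.

Choose a coordinate $z$ with $\infty\notin A$, and five points $a_1,\dots,a_5\in A$. Put $q_0=dz^2/\prod_i(z-a_i)$, and apply (11) to $q=(z-a)q_0$ for every $a\in\mathbb C$. We obtain $F*J=0$, where
$$F=(p_*\phi)\,\bar q_0/|q_0|\in L^1(\mathbb C),\qquad J(z)=\bar z/|z|\in L^\infty(\mathbb C).$$
It follows that the Fourier transform $\hat F$ vanishes on the support of $\hat J$ [Ru, Theorem 9.3]. This support is invariant under rotations and dilations. It is not contained in $\{0\}$, because $J$ is not a polynomial. So it is the whole plane, and $F=0$. This is a contradiction. ∎

*Proof of Theorem B for $d\ge4$.* A multisection gives a section over the finite covering space of pairs (curve, chosen point). So suppose that the universal curve has a continuous section over a connected finite covering $B\to U_{d,2}$.

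By the Riemann existence theorem, $B$ is a smooth quasi-projective variety. The variation is $\binom{d+2}2-9\ge6$. By Theorem A there is an algebraic section $s$. For each smooth plane curve $C$ of degree $d$, let $Z(C)\subset C$ be the nonempty set of values of $s$ at the points of $B$ above $C$.

Suppose that $d\ge5$. In any system of linear coordinates, the smooth curves
$$y^d=z\prod_{i=1}^{d-1}(x-a_iz),\qquad a_1=0,\ a_2=1,$$
form a family over $\mathcal T_{0,d}$ as in Lemma 5.1. Since $\mathcal T_{0,d}$ is simply connected, its map to $U_{d,2}$ lifts to $B$, and the lift can be prescribed at one point. Hence $Z(C)\subset\{y=0\}$ for every curve in this family.

After a linear change of $x$ and $z$, this applies to every smooth curve $y^d=f(x,z)$. For the Fermat curve it applies to each of the three coordinates. Thus $Z(C)\subset\{x=y=z=0\}=\emptyset$, a contradiction.

Suppose that $d=4$. The smooth quartics
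$$y^3z=\prod_{i=1}^4(x-a_iz)$$
are triple covers of $\mathbb P^1$, totally ramified over $a_1,\dots,a_4,\infty$. The same argument over $\mathcal T_{0,5}$ gives $Z(C)\subset\{yz=0\}$. Now take
$$C:\quad x^4=z(y^3-z^3).$$
This curve has the same equation in the coordinates $x'=\sqrt3\,x$, $y'=y+2z$, $z'=y-z$, because $z'(y'^3-z'^3)=9z(y^3-z^3)$. A point of $Z(C)$ therefore satisfies both $yz=0$ and $(y+2z)(y-z)=0$. This forces $y=z=0$ and then $x=0$, a contradiction. ∎

## 6. Plane curves of degree at most three

### Lines and conics

The space $U_{1,2}\cong\mathbb P^2$ is simply connected. A section would split the tautological rank-two bundle into line bundles. This is impossible, because its total Chern class $1-\xi+\xi^2$, with $\xi$ the hyperplane class, does not factor over $\mathbb Z$.

The $2$-connected group $\mathrm{SL}_3(\mathbb C)$ acts transitively on $U_{2,2}$ and on the universal conic. The identity components of the stabilizers are $\mathrm{SO}_3(\mathbb C)$ and its Borel subgroup. So the two spaces have second homotopy groups $\mathbb Z/2$ and $\mathbb Z$, respectively. A section over a covering space would embed $\mathbb Z/2$ in $\mathbb Z$, which is impossible.

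### Cubics

Let $Z$ be an $n$-multisection over $U_{3,2}$. For a smooth cubic $C$, let $\Gamma\subset\mathrm{SL}_3=\mathrm{SL}_3(\mathbb C)$ be its finite stabilizer. Pulling back along the orbit map $\mathrm{SL}_3/\Gamma\to U_{3,2}$ gives a monodromy action of $\Gamma=\pi_1(\mathrm{SL}_3/\Gamma)$ on the finite set $Z(C)$.

**Lemma 6.1.** *As a $\Gamma$-set, $Z(C)$ is isomorphic to a subset of $C$ that is invariant under the projective action of $\Gamma$.*

*Proof.* Over $\mathrm{SL}_3/\Gamma$ we have a bundle of tori with $n\ge1$ marked points. Its underlying torus bundle is $\mathrm{SL}_3\times_\Gamma C$.

By Nielsen realization [Ke], the monodromy $\Gamma\to\mathrm{Mod}(C,Z(C))$ is realized by a holomorphic action on a complex torus $C'$ preserving a marked set $Z'$. The identity component of the homeomorphism group of a marked torus is contractible, so these bundles are determined by their monodromy. Our marked bundle is therefore isomorphic to $\mathrm{SL}_3\times_\Gamma(C',Z')$. In particular $Z(C)\cong Z'$ as $\Gamma$-sets.

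It remains to identify $C$ and $C'$ equivariantly. The common fundamental group of the two torus bundles is an extension of $\Gamma$ by $\mathbb Z^2$. It acts affinely on the universal covers of both $C$ and $C'$. Identify these two planes so that $\mathbb Z^2$ acts by the same translations.

The linear parts of the two actions then agree, since both are given by conjugation on $\mathbb Z^2$. The translation parts differ by a cocycle $\Gamma\to\mathbb R^2$. This is a coboundary because $\Gamma$ is finite. So the two actions are conjugate by a translation. ∎

*Proof of Theorem B for $d=3$.* Consider the connected family of smooth cubics
$$C_{a,b}:\quad y^2z=x^3+axz^2+bz^3 .$$
The matrix $\iota=\operatorname{diag}(-1,1,-1)$ acts on each of them by $-1$ in the group law. Choose a path $g_u$ from $1$ to $\iota$ in $\mathrm{SL}_3$. The loops $u\mapsto g_uC_{a,b}$ are all freely homotopic. Hence the number $e$ of fixed points of the monodromy action of $\iota$ on $Z(C_{a,b})$ is independent of $(a,b)$.

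For $C=C_{a,b}$, the group $\Gamma$ acts on $C$ with image $C[3]\rtimes\operatorname{Aut}(C,0)$. The invariant set in Lemma 6.1 is therefore the preimage, under multiplication by $3$, of an $\operatorname{Aut}(C,0)$-invariant set $W$. Multiplication by $3$ is the identity on $C[2]$, so
$$|W|=n/9,\qquad|W\cap C[2]|=e.$$

Take $C$ with $\operatorname{Aut}(C,0)\cong\mathbb Z/4$. This group acts freely outside $C[2]$, so $n/9-e\equiv0\pmod4$.

Take $C$ with $\operatorname{Aut}(C,0)\cong\mathbb Z/6$. The non-free orbits are the origin, the three points of order $2$, and one pair of points of order $3$. So $e\in\{0,1,3,4\}$, and $n/9-e\equiv0$ or $2\pmod6$.

Together these give $n/9-e\equiv0$ or $8\pmod{12}$. Hence
$$n/9\equiv0,1,3,4,8,9\ \text{or}\ 11\pmod{12}.$$

Conversely, the torsion constructions and [BC, Theorem 1.9] give multisections of every positive degree
$$9(\varepsilon_1+3\varepsilon_2+8\varepsilon_3+12k),\qquad\varepsilon_i\in\{0,1\},\ k\ge0 .$$
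These are exactly the positive integers in the seven stated residue classes. This completes the proof of Theorem B. ∎

## 7. Proof of Theorem C

Let $F\subset\mathbb P^N$ be the Fermat hypersurface of degree $d$. Let $A\subset\mathrm U(N+1)$ be the group of diagonal matrices whose entries are $d$-th roots of unity, and put $M=\mathrm U(N+1)/A$. Let $L_i$ be the line bundle on $M$ whose fibre at $gA$ is $\mathbb C\,ge_i$, for $0\le i\le N$. Write $x_i=c_1(L_i)$.

We have $H^2(\mathrm U(N+1);\mathbb Z)=0$, and $H^1(\mathrm U(N+1);\mathbb Z)$ is generated by the determinant. The spectral sequence of the covering $\mathrm U(N+1)\to M$ therefore gives
$$H^2(M;\mathbb Z)=\Big(\bigoplus_{i=0}^N(\mathbb Z/d)\,x_i\Big)\Big/\langle x_0+\dots+x_N\rangle .$$

The symmetric group $S_{N+1}$ acts on $M$ by right multiplication and permutes the $x_i$. It has no nonzero invariants in $H^2(M;\mathbb Z)$. Indeed, if $\sum a_ix_i$ is invariant, then each $(a_i-a_j)(x_i-x_j)$ is a multiple of $x_0+\dots+x_N$ in the direct sum. Since $N\ge2$, looking at a third coordinate shows that this multiple is zero. So all the $a_i$ are equal.

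The map $M\to U_{d,N}$, $gA\mapsto gF$, is $S_{N+1}$-invariant. A continuous section of the universal hypersurface would thus give an $S_{N+1}$-invariant line subbundle $L\subset\mathbb C^{N+1}=\bigoplus L_i$, whose fibre at $gA$ represents a point of $gF$. By the previous paragraph, $c_1(L)=0$, so $L$ is trivial.

Since $[e_0]\notin F$, the projection $L\to L_1\oplus\dots\oplus L_N$ vanishes nowhere. Hence
$$0=c_N(L_1\oplus\dots\oplus L_N)=(-x_0)^N .$$

On the other hand, $x_0^N$ is the pullback of a generator of $H^{2N}(\mathbb P^N;\mathbb Z)$ under the composite $M\to\mathrm{Fl}(\mathbb C^{N+1})\to\mathbb P^N$. Both maps are injective on cohomology with coefficients in $\mathbb Z/d$. For the second, this is the Leray–Hirsch theorem. The first is an iterated circle bundle whose Euler classes are divisible by $d$, so injectivity follows from the Gysin sequence. Therefore $x_0^N\ne0$, a contradiction. ∎

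Farb's question for $N\ge3$ and $n\ge2$ is not settled here.

## References

* [BC] I. Banerjee, W. Chen, *Choosing points on cubic plane curves: rigidity and flexibility*, arXiv:2101.03824.
* [Be] L. Bers, *Fiber spaces over Teichmüller spaces*, Acta Math. 130 (1973).
* [Bo] A. Borel, *Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem*, J. Differential Geom. 6 (1972).
* [CG] M. Cornalba, P. Griffiths, *Analytic cycles and vector bundles on non-compact algebraic varieties*, Invent. Math. 28 (1975).
* [Che] S.-Y. Cheng, *Liouville theorem for harmonic maps*, Proc. Sympos. Pure Math. 36 (1980).
* [ChL] L. Chen, *The universal $n$-pointed surface bundle only has $n$ sections*, arXiv:1611.04624.
* [ChW] W. Chen, *Obstructions to choosing distinct points on cubic plane curves*, arXiv:1806.10207.
* [CS] L. Chen, N. Salter, *The Birman exact sequence does not virtually split*, arXiv:1804.11235.
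* [DM] G. Daskalopoulos, C. Mese, *Infinite energy maps and rigidity*, arXiv:2112.13961.
* [EK] C. Earle, I. Kra, *On sections of some holomorphic families of closed Riemann surfaces*, Acta Math. 137 (1976).
* [F] B. Farb, *Rigidity of moduli spaces and algebro-geometric constructions*, arXiv:2302.06369.
* [Ga] F. Gardiner, *Teichmüller Theory and Quadratic Differentials*, Wiley, 1987.
* [GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.
* [Ha] R. Hain, *Rational points of universal curves*, arXiv:1001.5008.
* [Hu] J. Hubbard, *Sur les sections analytiques de la courbe universelle de Teichmüller*, Mem. Amer. Math. Soc. 166 (1976).
* [IS] Y. Imayoshi, H. Shiga, *A finiteness theorem for holomorphic families of Riemann surfaces*, in *Holomorphic Functions and Moduli II*, Springer, 1988.
* [Ke] S. Kerckhoff, *The Nielsen realization problem*, Ann. of Math. 117 (1983).
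* [KP] S. Kovács, Z. Patakfalvi, *Projectivity of the moduli space of stable log-varieties and subadditivity of log-Kodaira dimension*, J. Amer. Math. Soc. 30 (2017); arXiv:1503.02952.
* [LS] N. Li, M. Sheng, *Nonlinear Bochner–Kodaira–Nakano identity and nonlinear Hodge correspondence for morphisms*, arXiv:2607.13450.
* [LW1] M. Luo, T. Watanabe, *On the Birman exact sequence of the subgroups of the mapping class group of genus three*, arXiv:2502.14343.
* [LW2] M. Luo, T. Watanabe, *The section conjecture for generic pointed curves*, arXiv:2610.24986.
* [N] W. Nizioł, *Toric singularities: log-blow-ups and global resolutions*, J. Algebraic Geom. 15 (2006).
* [Ru] W. Rudin, *Functional Analysis*, 2nd ed., McGraw-Hill, 1991.
* [Si] Y.-T. Siu, *The complex-analyticity of harmonic maps and the strong rigidity of compact Kähler manifolds*, Ann. of Math. 112 (1980).
* [X] S. S. Xu, *Section conjectures over $\mathbb C$ and Kodaira fibrations*, with an appendix by S. E. B. Lee and C. A. Serván, arXiv:2407.03248.
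* [Y] J. Yao, *Rigidity of multisections to the universal cubic plane curve*, arXiv:2607.14128.
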